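\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Strong convergence of deterministic unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct, by a fixed formula and with no use of probability, unitary representations of the free group that converge strongly to the regular representation. They are perturbations of rank $o(p)$ of the action of two integer matrices on the projective line modulo a prime $p$, and the error is $O((\log\log p)^2/(\log p)^{1/3})$. This answers the question of a deterministic construction, recorded by Magee and by van Handel.
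\end{abstract}

\section{Introduction}

Voiculescu discovered in 1991 that large independent random matrices behave like free random variables \cite{V1}. For unitary matrices this is best expressed in terms of representations. Let $F$ be the free group on $g_1,g_2$, let $\lambda$ be its left regular representation, and put $\tau(a)=a(e)$ for $a\in\C[F]$. Finite dimensional unitary representations $U_n$ of $F$ \emph{converge weakly} if the normalized traces satisfy $\tr U_n(a)\to\tau(a)$ for all $a\in\C[F]$. They \emph{converge strongly} if, in addition,
\begin{equation}\label{strong}
\lim_{n\to\infty}\|U_n(a)\|=\|\lambda(a)\|,\qquad a\in\C[F].
\end{equation}

Weak convergence needs no randomness. The matrices
\begin{equation}\label{sanov}
g_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad g_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}
\end{equation}
generate a free group, which acts on the projective line $\mathbb P^1(\F_p)$ for each prime $p$. The associated permutation representations $\rho_p$, of dimension $p+1$, converge weakly by an argument of Margulis \cite{Mar}.

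Strong convergence is much harder to obtain. Voiculescu asked whether it is possible \cite{V3}, because it implies that $\mathrm{Ext}(C^*_\lambda(F))$ is not a group. Haagerup and Thorbj{\o}rnsen showed that it is, using Gaussian matrices \cite{HT}. It was later established for Haar unitaries \cite{CM}, for random permutations \cite{BoC,CGTV}, and for tensor products of independent G.U.E.\ matrices \cite{BC,CGV}. All these proofs are probabilistic. The construction of an explicit example is stated as an open problem by Magee \cite[Section 2.2]{Ma}, who had it pointed out to him by Wigderson, and by van Handel \cite{vH}.

In Section \ref{S:constr} we define unitary matrices of size $p+1$ of the form
$$
U_p(g_i)=\rho_p(g_i)\exp(V_i\Theta-\Theta V_i^*),\qquad i=1,2,
$$
where $\Theta$ is positive and $V_1,V_2$ are partial isometries. Our main result is the following. We write $\|a\|_1$ and $\|a\|_2$ for the $\ell^1$ and $\ell^2$ norms of the coefficients of $a$.

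\begin{theorem}\label{main}
The representations $U_p$ converge strongly as $p\to\infty$. More precisely, there are absolute constants $c,C>0$ such that for all large primes $p$,
$$
\rank\big(U_p(g_i)-\rho_p(g_i)\big)\le p\,e^{-c(\log p)^{2/3}},\qquad i=1,2,
$$
and
\begin{equation}\label{rate}
\big|\,\|U_p(a)\|-\|\lambda(a)\|\,\big|\le C\,\frac{(\log\log p)^2}{(\log p)^{1/3}}
\end{equation}
for every selfadjoint $a\in\C[F]$ with $\|a\|_1\le1$ that is supported on words of length at most $\frac17\log\log p$.
\end{theorem}

Since \eqref{rate} is uniform in $a$, it extends to tensor products.

\begin{corollary}\label{tensor}
Let $p'=p'(p)$ be primes with $p'\to\infty$ and $\log p'=o(\log\log p)$. Then the representations $(w,w')\mapsto U_p(w)\otimes U_{p'}(w')$ of $F\times F$ converge strongly to its regular representation.
\end{corollary}

Let $\varphi$ be a continuous real function on the circle that sends Haar measure to the semicircle law. The Hermitian matrices $\varphi(U_p(g_1^jg_2g_1^{-j}))$, $1\le j\le r$, then converge strongly to a free semicircular system. Corollary \ref{tensor} thus gives a deterministic counterpart, with legs of different sizes, of the theorem of Belinschi and Capitaine \cite{BC}. Theorem \ref{main} also frees from probability the results that are reduced to the free group by deterministic arguments, such as the existence of strongly convergent unitary representations of limit groups \cite{LM} and of virtually special groups \cite{GKMP}.

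We should say in what sense the matrices are explicit. They are computed from $\rho_p$ using one spectral projection, linear spans, a greedy choice of distant points, and Gram--Schmidt orthonormalization. No candidates are tried and discarded, and the proof does not presuppose that strongly convergent matrices exist. On the other hand, their entries are not given by an arithmetic expression, and they are not permutation matrices. We do not decide whether $\rho_p$ itself converges strongly on the orthogonal complement of the constants.

The closest earlier work is that of O'Donnell and Wu \cite{OW}, which builds on \cite{MOP}. For a fixed accuracy and a fixed degree, they give a deterministic polynomial time algorithm that outputs suitable permutation matrices. It is a derandomization of \cite{BoC}: it searches through pseudorandom candidates, and it succeeds because a random candidate does. Shlyakhtenko recently examined a natural deterministic model, matrices with fermionic entries, and found that it converges weakly but not strongly \cite{Sh}.

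Our argument partly resembles the scheme of \cite{BC}. There the eigenvalues outside the limiting spectrum, the \emph{outliers}, are counted by a trace, and an operator on a tensor product is handled one leg at a time, by expanding it in the words of one leg while the other leg supplies coefficients. In \cite{BC} an expansion in the dimension then shows that there are no outliers. For $\rho_p$ no such expansion is available, and the trace only shows that outliers are rare. We therefore introduce a second leg in order to remove them. It is a family of representations $\sigma_\theta$, $0\le\theta\le\pi/2$, with $\sigma_0=1\oplus\lambda\oplus\lambda$ and $\sigma_{\pi/2}=\lambda$. Near the outliers we use $\theta=\pi/2$, and the norm of $\sigma_\theta\otimes\rho_p$ is controlled by the leg $\sigma_\theta$. Elsewhere it is controlled by the leg $\rho_p$, for every $\theta$, so the angle can return slowly to $0$. Finally, the two copies of $\lambda$ need not be added, because large enough pieces of them are already present in $\rho_p$.

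Several ingredients are classical. The family $\sigma_\theta$ is a form of the representations of Pytlik and Szwarc \cite{PS}, and such homotopies underlie the work of Pimsner and Voiculescu \cite{PV} and of Julg and Valette \cite{JV}. Running a homotopy slowly along a filtration goes back to Berg \cite{Be} and Voiculescu \cite{V2}. Modifying a graph at distant tree-like points is used by Alon \cite{Al}. Haagerup's inequality applied to high powers is used as in \cite{LM}.

The paper is organized as follows. Section \ref{S:constr} gives the construction for a general action of $F$ and restates Theorem \ref{main} in that setting (Theorem \ref{general}). Section \ref{S:haag} reduces the problem to the estimate \eqref{key}. Section \ref{S:count} counts the outliers and shows that the construction is well defined. Section \ref{S:deform} studies the tensor products $\sigma_\theta\otimes\rho$, and Section \ref{S:proof} proves \eqref{key}.

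\section{From permutations to unitary matrices}\label{S:constr}

Let $S=\{g_1^{\pm1},g_2^{\pm1}\}$ and let $B_\ell$ be the set of words of length at most $\ell$, so that $|B_\ell|<2\cdot3^\ell$. We write $w=x\cdot u\cdot y$ when $w=xuy$ and $|w|=|x|+|u|+|y|$. For $f\in\C[F]$, $x,y\in F$ and $\ell\ge0$, define $f_{x,y,\ell}\in\C[F]$ by
$$
f_{x,y,\ell}(u)=\begin{cases}f(xuy)&\text{if }|u|=\ell\text{ and }|xuy|=|x|+\ell+|y|,\\0&\text{otherwise.}\end{cases}
$$
Fix a large integer $m$ and set
$$
d=\lfloor\tfrac12\log_3m\rfloor,\quad L=md,\quad J=L^2,\quad M=J+2L,\quad R=2JL,\quad \Lambda=3(L+1).
$$
Let $F$ act on a totally ordered set $\Omega$ with $N$ points, and let $\rho$ be the permutation representation on $\cH=\ell^2(\Omega)$. We assume that
\begin{equation}\label{hyp}
\text{every }w\in B_R\setminus\{e\}\text{ fixes at most }9^{-R}N\text{ points of }\Omega.
\end{equation}

\medskip\noindent\emph{Step 1: the outliers.}
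Let $\cA$ be the set of selfadjoint $a\in\C[F]$ that are supported on $B_d$, have coefficients in $m^{-2}(\mathbb Z+i\mathbb Z)$, and satisfy $\|a\|_1\le1$. Let $\cT$ be the set of nonzero elements $(a^m)_{x,y,\ell}$ with $a\in\cA$, $x,y\in B_L$ and $0\le\ell\le L$. Put
$$
b=\sum_{h\in\cT}\left(\frac{h^*h}{\Lambda^2\|h\|_2^2}\right)^{J}\in\C[F].
$$
Let $K_0\subset\cH$ be the sum of the eigenspaces of $\rho(b)$ with eigenvalue greater than $1$.

\medskip\noindent\emph{Step 2: the angle.}
Let $K_j$ be the span of the spaces $\rho(w)K_0$, $w\in B_j$, and put $K=K_M$. Let $E_0,E_1,\dots,E_M,E_{M+1}$ be the orthogonal projections onto
$$
K_0,\quad K_1\ominus K_0,\quad\dots,\quad K_M\ominus K_{M-1},\quad K^\perp.
$$
We call their ranges the \emph{layers}. Set
$$
\Theta=\sum_{j=0}^{M+1}\theta_jE_j,\qquad
\theta_j=\begin{cases}\pi/2&\text{if }j\le2L,\\ \pi(M-j)/(2J)&\text{if }2L\le j\le M,\\ 0&\text{if }j=M+1.\end{cases}
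$$
The operator $\Theta$ vanishes on $K^\perp$.

\medskip\noindent\emph{Step 3: two copies of $K$.}
Go through $\Omega$ in order. Keep a point if no element of $B_{4L}\setminus\{e\}$ fixes it and it does not lie in $B_{4L}y$ for a point $y$ kept earlier. Call $Y$ the set of kept points, and put
$$
W=\ell^2(Y)\cap K_{M+4L}^\perp .
$$
Project the standard basis of $\cH$ onto $K$ and onto $W$, and apply Gram--Schmidt, omitting zero vectors. This gives ordered orthonormal bases of $K$ and $W$. Let $\kappa=\dim K$; we shall see that $\dim W>2\kappa$. Let $V_1$ send the basis of $K$ to the first $\kappa$ basis vectors of $W$, and let $V_2$ send it to the next $\kappa$. Both are zero on $K^\perp$.

\medskip\noindent\emph{Step 4: the representation.}
Define a unitary representation $U$ of $F$ on $\cH$ by
\begin{equation}\label{defU}
U(g_i)=\rho(g_i)e^{D_i},\qquad D_i=V_i\Theta-\Theta V_i^*,\qquad i=1,2.
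\end{equation}

\begin{theorem}\label{general}
There are absolute constants $m_0,C$ such that the following holds whenever $m\ge m_0$ and \eqref{hyp} is satisfied. The representation $U$ is well defined,
$$
\rank\big(U(g_i)-\rho(g_i)\big)\le2\cdot3^{11L-L^2}N,\qquad i=1,2,
$$
and for every selfadjoint $a$ supported on $B_d$ with $\|a\|_1\le1$,
$$
\big|\,\|U(a)\|-\|\lambda(a)\|\,\big|\le C\,\frac{\log m}{m}.
$$
\end{theorem}

We define $U_p$ as the representation $U$ obtained from $\Omega=\mathbb P^1(\F_p)$, ordered as $0,1,\dots,p-1,\infty$, with $m$ the largest integer for which $2\cdot9^R\le p+1$.

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{general}]
Let $w\in B_R\setminus\{e\}$. As an integer matrix, $w$ differs from $\pm I$, since the group generated by \eqref{sanov} is free. The entries of $w\mp I$ have modulus at most $3^R+1<p$. Hence $w$ is not scalar modulo $p$, and it fixes at most $2\le9^{-R}(p+1)$ points. This is \eqref{hyp}.

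As $R=2L^3$, the choice of $m$ gives
$$
L\asymp(\log p)^{1/3},\qquad d\sim\frac{\log\log p}{6\log3},\qquad m\asymp\frac{(\log p)^{1/3}}{\log\log p}.
$$
Since $6\log3<7$, Theorem \ref{general} yields the rank bound and \eqref{rate}. For an arbitrary $a\ne0$, apply \eqref{rate} to $a^*a/\|a\|_1^2$ to get \eqref{strong}. For fixed $w\ne e$, the matrix $U_p(w)-\rho_p(w)$ has rank $o(p)$ and norm at most $2$, so $\tr U_p(w)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tensor}]
The traces factor, so only the norms need attention. Let $z\in\C[F\times F]$ be supported on $B_n\times F$, with $\|z\|_1\le1$. Put
$$
\alpha=\|(\lambda\otimes U_{p'})(z)\|,\qquad\alpha'=\|(U_p\otimes U_{p'})(z)\|,\qquad D=p'+1.
$$
Fix $0<\eta<1/(14n)$ and let $q=\lfloor\eta\log\log p\rfloor$. Evaluating $(z^*z)^q$ in $U_{p'}$ on the second leg gives a $D\times D$ matrix over $\C[F]$. Its diagonal entries are selfadjoint, are supported on $B_{2qn}$, and have $\ell^1$ norm at most $1$. So \eqref{rate} applies to them; call $\varepsilon_p$ its right-hand side.

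A positive operator matrix $T$ satisfies $\max_i\|T_{ii}\|\le\|T\|\le\sum_i\|T_{ii}\|$. Therefore
$$
\alpha'^{2q}\le D(\alpha^{2q}+\varepsilon_p),\qquad\alpha^{2q}\le D(\alpha'^{2q}+\varepsilon_p).
$$
Now $D^{1/(2q)}\to1$ and $\varepsilon_p^{1/(2q)}\to e^{-1/(6\eta)}$. As $\eta$ can be arbitrarily small, $\alpha-\alpha'\to0$.

Finally, the convergence of norms in \eqref{strong} persists when the coefficients are taken in a fixed exact $C^*$-algebra, with the minimal tensor norm \cite[Section 2.4]{vH}. The algebra $C^*_\lambda(F)$ is exact \cite[Chapter 5]{BO}, so $\alpha\to\|(\lambda\otimes\lambda)(z)\|$.
\end{proof}

From now on $m$ is sufficiently large and \eqref{hyp} holds.

\section{Haagerup's inequality and the main estimate}\label{S:haag}

We use two standard facts about $\lambda$. The first is Haagerup's inequality \cite[Lemma 1.4]{Ha}: if $h$ is supported on the words of length exactly $\ell$, then
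\begin{equation}\label{haag}
\|\lambda(h)\|\le(\ell+1)\|h\|_2 .
\end{equation}
Summing over $\ell$, we get
\begin{equation}\label{haag2}
\|f\|_2\le\|\lambda(f)\|\le(L+1)^{3/2}\|f\|_2\qquad\text{for }f\text{ supported on }B_L.
\end{equation}
The second is Fell's absorption principle \cite[Section 2.5]{BO}: for every unitary representation $\rho$, the representation $\lambda\otimes\rho$ is equivalent to a multiple of $\lambda$. We also use Jensen's inequality in the form
\begin{equation}\label{jensen}
\langle Tv,v\rangle^k\le\langle T^kv,v\rangle,\qquad T\ge0,\quad\|v\|=1,\quad k\ge1.
\end{equation}

The norm estimate in Theorem \ref{general} follows from the next statement, which is proved in Section \ref{S:proof}.

\begin{proposition}\label{keyprop}
For every $a\in\cA$,
\begin{equation}\label{key}
\|U(a)\|\le(2L+2)^{3/m}\left(\|\lambda(a)\|+\frac\pi m\right).
\end{equation}
Moreover, there is a unit vector $v_0$ such that the vectors $U(w)v_0$, $w\in B_L$, are orthonormal.
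\end{proposition}

Indeed, let $a$ be selfadjoint, supported on $B_d$, with $\|a\|_1\le1$. Round the real and imaginary parts of its coefficients toward zero, to multiples of $m^{-2}$. This gives $a'\in\cA$ with $\|a-a'\|_1\le\sqrt2\,|B_d|m^{-2}\le1/m$. Since $L\le m^2$ and $\|\lambda(a')\|\le1$, the estimate \eqref{key} for $a'$ gives
$$
\|U(a)\|\le\|\lambda(a)\|+C\,\frac{\log m}{m}.
$$
In the other direction, $a^m$ is supported on $B_L$, so \eqref{haag2} gives
$$
\|U(a)\|^m\ge\|U(a^m)v_0\|=\|a^m\|_2\ge(L+1)^{-3/2}\|\lambda(a)\|^m .
$$
Taking $m$-th roots yields the matching lower bound.

\section{Counting the outliers}\label{S:count}

\subsection{The spaces $K_j$}

\begin{lemma}\label{outliers}
\begin{enumerate}
\item If $v\perp K_0$ and $h\in\cT$, then $\|\rho(h)v\|\le\Lambda\|h\|_2\|v\|$.
\item $\dim K_{M+4L}\le3^{11L-J}N$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\perp K_0$ is a unit vector, then $\langle\rho(b)v,v\rangle\le1$. Each summand of $\rho(b)$ is positive, so it satisfies the same inequality. The first claim now follows from \eqref{jensen}.

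Since $|B_d|\le2\sqrt m$, we have $|\cA|\le(2m^2+1)^{4\sqrt m}\le3^m$. Hence
$$
|\cT|\le3^m|B_L|^2(L+1)\le3^{4L}.
$$
Each $h\in\cT$ is supported on the words of a single length $\ell\le L$. By \eqref{haag}, $\|\lambda(h)\|\le\frac13\Lambda\|h\|_2$. Also $\|h\|_1^2\le2\cdot3^L\|h\|_2^2$. Thus
$$
\tau(b)\le3^{4L-2J},\qquad\|b\|_1\le3^{4L+JL}.
$$
The element $b$ is supported on $B_R$, and $\Tr\rho(w)$ is the number of fixed points of $w$. By \eqref{hyp} and $9^{-R}=3^{-4JL}$,
$$
\dim K_0\le\Tr\rho(b)\le N\tau(b)+9^{-R}N\|b\|_1\le2\cdot3^{4L-2J}N.
$$
As $M+4L=J+6L$, we conclude that $\dim K_{M+4L}\le2\cdot3^{J+6L}\dim K_0\le3^{11L-J}N$.
\end{proof}

For $s\in S$ we have $\rho(s)K_j\subset K_{j+1}$. Hence $E_i\rho(s)E_j=0$ for $i>j+1$. Taking adjoints, we obtain
\begin{equation}\label{prop}
E_i\,\rho(s)\,E_j=0\qquad\text{whenever }|i-j|>1,\ s\in S.
\end{equation}

\subsection{The space $W$}

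\begin{lemma}\label{wander}
We have $\dim W>2\kappa$. The spaces $\rho(w)W$, $w\in B_{2L}$, are orthogonal to each other and to $K_{M+2L}$.
\end{lemma}

\begin{proof}
By \eqref{hyp}, at most $|B_{4L}|9^{-R}N\le N/2$ points are fixed by some element of $B_{4L}\setminus\{e\}$. Every other point lies in $B_{4L}y$ for some $y\in Y$. So $|Y|\ge N/(2|B_{4L}|)\ge3^{-5L}N$. Since $J=L^2$, Lemma \ref{outliers} gives
$$
\dim W-2\kappa\ge|Y|-3\dim K_{M+4L}\ge\big(3^{-5L}-3^{11L+1-L^2}\big)N>0.
$$

Suppose $wy=w'y'$ with $w,w'\in B_{2L}$ and $y,y'\in Y$. Then $y'\in B_{4L}y$ and $y\in B_{4L}y'$, which forces $y=y'$, and then $w=w'$. So the spaces $\rho(w)W$ have disjoint supports. Finally, $\rho(w^{-1})K_{M+2L}\subset K_{M+4L}$ for $w\in B_{2L}$, and this space is orthogonal to $W$.
\end{proof}

In particular, $U$ is well defined. The operator $D_i$ is skew-adjoint and vanishes on the orthogonal complement of $K\oplus V_iK$. Hence $\rank(U(g_i)-\rho(g_i))\le2\kappa$, and Lemma \ref{outliers} gives the rank bound of Theorem \ref{general}.

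\section{A deformation of the regular representation}\label{S:deform}

\subsection{The representations $\sigma_\theta$}

Let $\cK$ be the Hilbert space with orthonormal basis consisting of a vector $\xi$ and vectors $\delta_{w,i}$, $w\in F$, $i=1,2$. Let $\sigma_0=1\oplus\lambda\oplus\lambda$, that is,
$$
\sigma_0(g)\xi=\xi,\qquad\sigma_0(g)\delta_{w,i}=\delta_{gw,i}.
$$
Define a skew-adjoint operator $\Delta_i$ by $\Delta_i\xi=\delta_{e,i}$ and $\Delta_i\delta_{e,i}=-\xi$, with $\Delta_i=0$ on the other basis vectors. For $0\le\theta\le\pi/2$, let $\sigma_\theta$ be the unitary representation given by
$$
\sigma_\theta(g_i)=\sigma_0(g_i)e^{\theta\Delta_i},\qquad i=1,2.
$$

We relabel the basis by the elements of $F$. Put $\eta_e=\xi$. If the reduced word $x$ ends, on the right, with $g_i$, put $\eta_x=\delta_{x,i}$. If it ends with $g_i^{-1}$, put $\eta_x=-\delta_{xg_i,i}$. With $c=\cos\theta$ and $t=\sin\theta$, we then have for every $s\in S$
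\begin{equation}\label{moves}
\begin{aligned}
\sigma_\theta(s)\eta_e&=c\,\eta_e+t\,\eta_s,\\
\sigma_\theta(s)\eta_{s^{-1}}&=t\,\eta_e-c\,\eta_s,\\
\sigma_\theta(s)\eta_x&=\eta_{sx}\qquad\text{for }x\notin\{e,s^{-1}\}.
\end{aligned}
\end{equation}
For $s=g_i$ this is the definition. For $s=g_i^{-1}$ it follows because the $2\times2$ matrix in the first two lines is its own inverse. We identify $\cK$ with $\ell^2(F)$ through the basis $(\eta_x)$, so that $\sigma_{\pi/2}=\lambda$.

Let $Q_s$ be the projection onto the words ending with $s$, and let $Q=\sum_{s\in S}Q_s$. Let $e_{x,z}$ be the matrix unit sending $\eta_z$ to $\eta_x$. Put $t_e=1$, and $t_x=t$ for $x\ne e$.

\begin{lemma}\label{expansion}
For every $w\in F$,
$$
\sigma_\theta(w)=(1-c)\sum_{s\in S}Q_s\lambda(w)Q_s+c\,Q\sigma_0(w)Q+\sum_{w=x\cdot u\cdot y}t_xt_y\,c^{|u|}\,e_{x,y^{-1}} .
$$
\end{lemma}

\begin{proof}
Apply the letters of the reduced word $w$ one after another, and expand by \eqref{moves}. This writes $\sigma_\theta(w)$ as a weighted sum over trajectories in $F$. Under a letter $s$ the possible moves are:
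\begin{itemize}
\item the plain move $x\to sx$, for $x\notin\{e,s^{-1}\}$, with weight $1$;
\item the move $e\to e$, with weight $c$;
\item the moves $e\to s$ and $s^{-1}\to e$, with weight $t$;
\item the jump $s^{-1}\to s$, with weight $-c$.
\end{itemize}
Suppose a move under $s$ ends at a word whose leftmost letter is $s$. The next letter of $w$ is not $s^{-1}$, so the next move is plain and without cancellation. By induction the same is true of all later moves. This applies after $e\to s$, after a jump, and after any plain move without cancellation.

Consequently, a trajectory that visits $e$ descends to $e$ by cancellations, stays there for some time, and then moves away for good. Each of the three stages may be empty. Such trajectories correspond to the factorizations $w=x\cdot u\cdot y$: they start at $y^{-1}$, end at $x$, and have weight $t_yc^{|u|}t_x$. They give the last sum.

A trajectory that avoids $e$ contains at most one jump, so the total contribution of these trajectories is an affine function of $c$. For $c=1$ it equals $Q\sigma_0(w)Q$. For $c=0$ only plain moves remain. A geodesic in the Cayley tree avoids $e$ exactly when its endpoints are nontrivial words with the same last letter. So the contribution for $c=0$ is $\sum_sQ_s\lambda(w)Q_s$.
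\end{proof}

\subsection{Tensor products with a fixed angle}

The expansion in the first leg reduces $\sigma_\theta\otimes\rho$ to elements of $\C[F]$ with scalar coefficients acting on the second leg. These are the elements that were collected in $\cT$.

\begin{lemma}\label{fixed}
Let $a\in\cA$, let $0\le\theta\le\pi/2$, and let $P$ be a projection on $\cH$ whose range is orthogonal to $K_L$. Then
$$
\|(\sigma_\theta\otimes\rho)(a)(1\otimes P)\|\le(2L+2)^{5/(2m)}\|\lambda(a)\|.
$$
\end{lemma}

\begin{proof}
Put $f=a^m$, and insert Lemma \ref{expansion} in $(\sigma_\theta\otimes\rho)(f)=\sum_wf(w)\,\sigma_\theta(w)\otimes\rho(w)$.

The first two terms give a convex combination of two operators. One is a block diagonal compression of $(\lambda\otimes\rho)(f)$, and the other is a copy of $((\lambda\oplus\lambda)\otimes\rho)(f)$. By Fell's absorption principle, this combination has norm at most $\|\lambda(f)\|$.

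The third term gives $\sum_{\ell=0}^Lc^\ell T_\ell$, where
$$
T_\ell=\sum_{x,y\in B_L}t_xt_y\;e_{x,y^{-1}}\otimes\rho(x)\rho(f_{x,y,\ell})\rho(y).
$$
For $y\in B_L$, the range of $\rho(y)P$ is orthogonal to $K_0$. The squared norm of an operator matrix is at most the sum of the squared norms of its entries. So Lemma \ref{outliers} gives
$$
\|T_\ell(1\otimes P)\|^2\le\Lambda^2\sum_{x,y}\|f_{x,y,\ell}\|_2^2\le\Lambda^2(L+1)\|f\|_2^2 .
$$
The last inequality holds because a word in $B_L$ has at most $L+1$ factorizations $x\cdot u\cdot y$ with $|u|=\ell$. Since $\|f\|_2\le\|\lambda(f)\|=\|\lambda(a)\|^m$, we obtain
$$
\|(\sigma_\theta\otimes\rho)(a)^m(1\otimes P)\|\le\big(1+3(L+1)^{5/2}\big)\|\lambda(a)\|^m\le(2L+2)^{5/2}\|\lambda(a)\|^m.
$$
Now apply \eqref{jensen} to $T=(\sigma_\theta\otimes\rho)(a)^2$ and unit vectors in the range of $1\otimes P$.
\end{proof}

\subsection{Tensor products with a slowly varying angle}

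We replace $\theta$ by the operator $\Theta$. Define a unitary representation $\widetilde U$ of $F$ on $\cK\otimes\cH$ by
$$
\widetilde U(g_i)=\big(\sigma_0(g_i)\otimes\rho(g_i)\big)\exp(\Delta_i\otimes\Theta),\qquad i=1,2.
$$
For $a\in\cA$, put
$$
A(a)=(2L+2)^{5/(2m)}\|\lambda(a)\|+\frac\pi m .
$$

\begin{proposition}\label{varying}
For every $a\in\cA$, we have $\|\widetilde U(a^m)\|\le(2L+1)^{1/2}A(a)^m$.
\end{proposition}

\begin{proof}
Fix $j\in\{0,\dots,M+1\}$. Write $U'=\sigma_{\theta_j}\otimes\rho$ and $\Pi_n=\sum_{|k-j|\le n}1\otimes E_k$. We have
$$
\exp(\Delta_i\otimes\Theta)=\sum_ke^{\theta_k\Delta_i}\otimes E_k .
$$
Hence, by \eqref{prop}, both $\widetilde U(s)$ and $U'(s)$ change the index of a layer by at most one, for $s\in S$. Since $|\theta_k-\theta_j|\le\pi|k-j|/(2J)$,
$$
\big\|\big(\widetilde U(s)-U'(s)\big)\Pi_n\big\|\le\frac{\pi(n+1)}{2J},\qquad s\in S,\quad n\ge0.
$$
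We telescope over the letters of each word in $B_d$ and use $\|a\|_1\le1$. This gives
\begin{equation}\label{freeze}
\big\|\big(\widetilde U(a)-U'(a)\big)\Pi_L\big\|\le d\,\frac{\pi(L+d)}{2J}\le\frac{\pi dL}{J}=\frac\pi m .
\end{equation}

If $j\le2L$, then $U'=\lambda\otimes\rho$, and $\|U'(a)\|=\|\lambda(a)\|$. If $j>2L$, then $\Pi_L=1\otimes P$ with the range of $P$ orthogonal to $K_L$, and Lemma \ref{fixed} applies. In both cases \eqref{freeze} gives $\|\widetilde U(a)\Pi_L\|\le A(a)$.

For $n\le m$, the range of $\widetilde U(a)^n(1\otimes E_j)$ lies in that of $\Pi_{nd}$, hence in that of $\Pi_L$. Therefore
$$
\|\widetilde U(a^m)(1\otimes E_j)\|\le A(a)^m\qquad\text{for every }j.
$$
Now write $v=\sum_jv_j$ with $v_j=(1\otimes E_j)v$. At most $2L+1$ of the vectors $\widetilde U(a^m)v_j$ have a nonzero component in any given layer. By the Cauchy--Schwarz inequality,
$$
\|\widetilde U(a^m)v\|^2\le(2L+1)\sum_j\|\widetilde U(a^m)v_j\|^2\le(2L+1)A(a)^{2m}\|v\|^2.\qedhere
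$$
\end{proof}

\section{Proof of the main estimate}\label{S:proof}

We compare $U$ with $\widetilde U$ near the perturbation, and with $\rho$ away from it. For $0\le n\le2L$, let
$$
\cN_n=K_{M+n}\oplus\bigoplus_{w\in B_n}\big(\rho(w)V_1K\oplus\rho(w)V_2K\big)\subset\cH .
$$
The sum is orthogonal by Lemma \ref{wander}. For $n<2L$ and $s\in S$, we have $\rho(s)\cN_n\subset\cN_{n+1}$. The operators $D_i$ take values in $\cN_0$ and vanish on $\cN_0^\perp$.

\medskip\noindent\emph{Vectors in $\cN_L$.}
Define an isometry $\Phi\colon\cN_{2L}\to\cK\otimes\cH$ by
$$
\begin{aligned}
\Phi v&=\xi\otimes v&&(v\in K_{M+2L}),\\
\Phi\,\rho(w)V_iv&=\delta_{w,i}\otimes\rho(w)v&&(v\in K,\ w\in B_{2L},\ i=1,2).
\end{aligned}
$$
It follows from the definition that
\begin{equation}\label{int1}
\Phi\,\rho(s)=\big(\sigma_0(s)\otimes\rho(s)\big)\Phi\qquad\text{on }\cN_{2L-1},\quad s\in S.
\end{equation}
We also have
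\begin{equation}\label{int2}
\Phi\,D_i=(\Delta_i\otimes\Theta)\,\Phi\qquad\text{on }\cN_{2L}.
\end{equation}
Indeed, for $v\in K_{M+2L}$ we have $D_iv=V_i\Theta v$, and both sides of \eqref{int2} send $v$ to $\delta_{e,i}\otimes\Theta v$. For $v\in K$ we have $D_iV_iv=-\Theta v$, and both sides send $V_iv$ to $-\xi\otimes\Theta v$. Both sides vanish on the remaining summands of $\cN_{2L}$.

Since $D_i$ preserves each $\cN_n$, the identity \eqref{int2} passes to the exponentials. Together with \eqref{int1}, it shows that for $s\in S$ and $n<2L$, the operator $U(s)$ maps $\cN_n$ into $\cN_{n+1}$ and $\Phi U(s)=\widetilde U(s)\Phi$ on $\cN_n$. Hence $\Phi U(w)=\widetilde U(w)\Phi$ on $\cN_L$ for all $w\in B_L$. By Proposition \ref{varying},
\begin{equation}\label{near}
\|U(a^m)v\|\le(2L+1)^{1/2}A(a)^m\|v\|,\qquad v\in\cN_L,\quad a\in\cA.
\end{equation}

\medskip\noindent\emph{Vectors orthogonal to $\cN_L$.}
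Let $v\perp\cN_L$. For $w\in B_L$ we have $\rho(w^{-1})\cN_0\subset\cN_L$, so $\rho(w)v\perp\cN_0$. Thus $e^{\pm D_i}$ fixes all the vectors $\rho(w)v$, $w\in B_L$. By \eqref{defU} and induction on the length of $w$,
\begin{equation}\label{same}
U(w)v=\rho(w)v,\qquad v\perp\cN_L,\quad w\in B_L.
\end{equation}
Let $a\in\cA$ and $f=a^m$, so that $f=\sum_{\ell=0}^Lf_{e,e,\ell}$. As $v\perp K_0$, Lemma \ref{outliers} and \eqref{haag2} give
\begin{equation}\label{far}
\|U(a^m)v\|\le\Lambda(L+1)^{1/2}\|f\|_2\|v\|\le3(L+1)^{3/2}\|\lambda(a)\|^m\|v\|\le A(a)^m\|v\|.
\end{equation}

\medskip\noindent\emph{Conclusion.}
The operator $U(a)$ is selfadjoint, so \eqref{near} and \eqref{far} yield
$$
\|U(a)\|^m=\|U(a^m)\|\le(2L+2)^{1/2}A(a)^m.
$$
Taking $m$-th roots gives \eqref{key}.

Finally, let $v_0$ be the $(2\kappa+1)$-th basis vector of $W$. It is orthogonal to $V_1K$ and $V_2K$, and by Lemma \ref{wander} to the other summands of $\cN_L$. By \eqref{same}, $U(w)v_0=\rho(w)v_0$ for $w\in B_L$, and these vectors are orthonormal by Lemma \ref{wander}.

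Proposition \ref{keyprop} is proved. With Sections \ref{S:haag} and \ref{S:count} it gives Theorem \ref{general}, from which Theorem \ref{main} and Corollary \ref{tensor} were deduced in Section \ref{S:constr}.

\end{document}
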